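# Pointwise behavior of orthonormal polynomials on sets with infinitely many gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\sigma$ be a positive measure on $[a,b]$ whose density $w$ satisfies Szegő's condition on a measurable set $E$. Nothing is assumed off $E$. We prove that the orthonormal polynomials satisfy
$$\limsup_{n\to\infty}\ \pi w(x)\sqrt{(x-a)(b-x)}\,P_n(x)^2\le 2\exp\Big\{\frac12\int_{[a,b]\setminus E}\frac{d\xi}{|\xi-x|}\Big\}$$
almost everywhere on $E$. For every $E$, equality holds almost everywhere for some measure with $w=1$ on $E$. This identifies the sets on which Szegő's condition forces the polynomials to be bounded almost everywhere. For a homogeneous set we show that the mean asymptotics of Peherstorfer and Yuditskii hold pointwise, up to a slowly varying phase, at almost every point where the integral is finite, and that they can fail at almost every other point. For a Cantor set with gap ratios $\varkappa_j$ the dividing line is $\sum j\varkappa_j<\infty$. The main tool is a Bessel inequality of Carleson's type which tolerates gaps. It is obtained by inserting dissipative steps into the continued fraction.

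## Introduction

Let $\sigma$ be a finite positive measure with infinite compact support, and let $w$ be the density of its absolutely continuous part. The orthonormal polynomials $P_n=P_n(\cdot,\sigma)$ obey
$$xP_n=p_nP_{n-1}+q_nP_n+p_{n+1}P_{n+1},\tag{0.1}$$
and $J$ denotes the Jacobi matrix with these coefficients. We are interested in the sequence $P_n(x)$ at individual points of the support. Where $w>0$ we can write $\sqrt{\pi w}\,P_n=\operatorname{Im}\Psi_n$ almost everywhere, with
$$\Psi_n(x)=\frac1{\sqrt{\pi w(x)}}\int\frac{P_n(\xi)\,d\sigma(\xi)}{\xi-x-i0}.$$

The classical descriptions of $P_n$ on the support hold in the mean. They are due to Szegő [18] for one interval and to Widom [20] for several. Peherstorfer and Yuditskii [11] reached sets with infinitely many gaps. A compact set $E$ is *homogeneous* if $|E\cap(x-r,x+r)|\ge\eta r$ for some $\eta>0$, all $x\in E$ and all $r<\operatorname{diam}E$. Its *Szegő class* $\mathrm{Sz}(E)$ consists of the measures with the following properties: $\log w$ is integrable with respect to the equilibrium measure of $E$, and off $E$ there are only isolated mass points, over which the Green's function is summable. For $\sigma\in\mathrm{Sz}(E)$ the matrix $J$ is asymptotic to an almost periodic matrix $\tilde J$, and the solutions of the recurrence for $\tilde J$ describe $P_n$ in the mean on $E$. See [11], and [12, 6] for the mass points in this generality.

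The pointwise problem is of a different nature. Rakhmanov [15] showed that $P_n(x)$ can be unbounded at a point even if $w$ is bounded below, so one looks for statements valid almost everywhere. For Cesàro means of $P_n^2$ these are known under a local Szegő condition on an interval [9, 19]. For the polynomials themselves, already the case of one interval is the nonlinear Carleson problem of Muscalu, Tao and Thiele [10]; see also [5, 2]. Its version for Dirac systems with $L^2$ potentials is the subject of Poltoratski's papers [13, 14], which we do not use. Denisov [7] proved that the phases of the solutions may diverge there; see also [8].

These works do not cover spectra with infinitely many gaps, where there is a further obstruction. Avila [1] disproved the Schrödinger conjecture, according to which generalized eigenfunctions are bounded almost everywhere on the absolutely continuous spectrum. This leaves three questions.

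a) For which sets $E$ does Szegő's condition on $E$ imply that $P_n(x)$ is bounded for almost every $x\in E$?

b) How large can the polynomials be, in terms of the geometry of $E$?

c) For which homogeneous sets, and in particular for which Cantor sets, do the asymptotics hold pointwise?

All three are answered by one quantity. For a measurable set $E\subset[a,b]$ put
$$\Lambda(x)=\int_{[a,b]\setminus E}\frac{d\xi}{|\xi-x|}\in[0,\infty].$$

**Theorem 0.1.** *Let $E\subset[a,b]$ be measurable.*

*1) If $\operatorname{supp}\sigma\subset[a,b]$ and $\int_E\log w\,dx>-\infty$, then for almost every $x\in E$*
$$\limsup_{n\to\infty}\ \pi w(x)\sqrt{(x-a)(b-x)}\,P_n(x)^2\le 2e^{\Lambda(x)/2}.\tag{0.2}$$

*2) There is a measure on $[a,b]$ which coincides with Lebesgue measure on $E$ and for which equality holds in (0.2) almost everywhere on $E$, including where $\Lambda=\infty$.*

So the answer to a) is: exactly the sets with $\Lambda<\infty$ almost everywhere on $E$. Taking $E=\{w>\delta\}$, one obtains from (0.2) a bound valid for every measure on $[a,b]$.

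**Corollary 0.2.** *Let $E$ be homogeneous, with convex hull $[a,b]$.*

*1) Let $\sigma\in\mathrm{Sz}(E)$, and let $\tilde\Psi_n$ belong to the half-line restriction of $\tilde J$. For almost every $x\in E$ with $\Lambda(x)<\infty$, the sequence $|\tilde\Psi_n(x)|$ is almost periodic and*
$$\sqrt{\pi w(x)}\,P_n(x)=\operatorname{Im}\big(e^{i\gamma_n(x)}\tilde\Psi_n(x)\big)+o(1),\tag{0.3}$$
*where the $\gamma_n(x)$ are real and $\gamma_{n+1}(x)-\gamma_n(x)\to0$.*

*2) There is $\sigma\in\mathrm{Sz}(E)$, with at most one mass point in each gap, such that $\sup_n|P_n(x)|=\infty$ for almost every $x\in E$ with $\Lambda(x)=\infty$.*

In view of [7] we make no claim that the phases $\gamma_n$ converge. The positive statements follow from the Main Theorem of Section 6. It says that the Stieltjes functions of the shifted matrices attain their boundary values uniformly with respect to the shift.

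Several ideas come from earlier work. The selection of pairs (time, interval) follows Carleson [4], in the form his argument takes in the $d$-adic model of [10]. Poisson averages of the entropy were applied to pointwise questions by Bessonov and Denisov [2]. The use of hyperbolic contraction goes back to Breimesser and Pearson [3], and the left-to-right ordering in Lemma 5.4 is borrowed from [7]. The new ingredient is Lemma 3.1. It allows us to lower the entropy on $E$ with an error proportional to the *first* power of the density of the gaps. Only with this power is the sum of the errors over all scales controlled by $\Lambda(x)$.

Section 1 collects the known results we need. In Section 2 the continued fraction is described in hyperbolic terms, and in Section 3 it is modified by dissipative steps. Section 4 contains the Bessel inequality and an oscillation estimate. Measures with large polynomials are constructed in Section 5. The last section proves the Main Theorem and the statements above.

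## 1. Preliminaries: Stieltjes functions and right limits

The letters $c,C$ denote positive absolute constants, and $\omega_z$ is the harmonic measure of the upper half-plane $\mathbb C_+$ at $z=x+iy$. For real $x$ we write $f(x)$ for $f(x+i0)$. Multiplying $\sigma$ by a constant changes neither $wP_n^2$ nor $\Psi_n$, so in this section $\sigma(\mathbb R)=1$.

Let $m_n(z)=\int(\xi-z)^{-1}d\sigma_n(\xi)$, where $\sigma_n$ is the spectral probability measure of $J$ with its first $n$ rows and columns deleted. Let $\psi_n(z)=\int(\xi-z)^{-1}P_n\,d\sigma$. Then $\psi_0=m_0$ and
$$-1/m_n=z-q_n+p_{n+1}^2m_{n+1},\qquad \psi_n=-p_nm_n\psi_{n-1},\qquad p_n(P_{n-1}\psi_n-P_n\psi_{n-1})=1.\tag{1.1}$$
Put $\Sigma=\{w>0\}$. For almost every $x\in\Sigma$ all $m_n(x)$ lie in $\mathbb C_+$, and (1.1) gives
$$\pi wP_n^2\le|\Psi_n|^2=\frac{|m_n|^2}{\operatorname{Im}m_n},\qquad \Psi_n=-p_nm_n\Psi_{n-1},\tag{1.2}$$
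$$\pi wP_n^2=\frac{\theta_n^2\operatorname{Im}m_n}{|m_n-\theta_n|^2},\qquad\text{where }\ \theta_n=-\frac{P_n}{p_nP_{n-1}}.\tag{1.3}$$

A *right limit* of $J$ is a two-sided matrix $J'$ with coefficients $\lim_kp_{n_k+j}$ and $\lim_kq_{n_k+j}$, where $n_k\to\infty$. Then $m_{n_k}\to m'$ in $\mathbb C_+$, where $m'$ is the Stieltjes function of the half $j\ge0$ of $J'$. The central diagonal entry $G'$ of $(J'-z)^{-1}$ satisfies
$$-1/G'=M_++M_-.$$
Here $M_+=-1/m'$, and $M_-$ is $(p_0')^2$ times the Stieltjes function of the half $j<0$. The matrix $J'$ is *reflectionless* on a set if $M_+=-\overline{M_-}$ almost everywhere on it. In that case $\operatorname{Re}G'=0$ and $\operatorname{Im}m'>0$ almost everywhere on this set.

**Theorem A** [16]. *Let $|\Sigma|>0$. Then $\inf p_n>0$, and every right limit of $J$ is reflectionless on $\Sigma$. For every Borel set $B\subset\Sigma$ and every interval $U$,*
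$$|\{x\in B:\theta_n(x)\in U\}|-\int_B\omega_{m_n(x)}(U)\,dx\to0.$$

The last assertion is the Jacobi version of the theorem of [3].

**Theorem B** [17, 11, 12, 6]. *Let $E$ be homogeneous.*

*1) A two-sided Jacobi matrix with spectrum $E$ which is reflectionless on $E$ is almost periodic. The spectral measures of its two halves belong to $\mathrm{Sz}(E)$ and are absolutely continuous on $E$.*

*2) For $\sigma\in\mathrm{Sz}(E)$ there is such a matrix $\tilde J$ with $p_n-\tilde p_n\to0$ and $q_n-\tilde q_n\to0$. It depends only on $w$ and on the positions of the mass points off $E$.*

## 2. The continued fraction in the hyperbolic metric

Let $d$ be the distance in $\mathbb C_+$ given by $|dm|/\operatorname{Im}m$, and let $B(z,r)$ be the closed hyperbolic ball. *Disc coordinates* are given by a Möbius map $\chi$ of $\mathbb C_+$ onto the unit disc. The point $\chi^{-1}(0)$ is their center. For $m\in\mathbb C_+$ and $\ell\in\mathbb C_-$ we write $u=\chi(m)$ and $v=1/\chi(\ell)$, so that $\bar v=\chi(\bar\ell)$. With $d=d(m,\bar\ell)$, put
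$$\Phi(m,\ell)=\log\frac{|1-uv|^2}{(1-|u|^2)(1-|v|^2)}=2\log\cosh\frac d2 .$$
Then
$$|u-\bar v|\le2\tanh\frac d2\le d,\qquad \tanh^2\frac d2\le\Phi\le d.\tag{2.1}$$

We pass to continuous time by setting $m(n,z)=m_n(z)$ and
$$m(t,z)=p_{n+1}^2m_{n+1}(z)-q_n+(n+1-t)z,\qquad n<t<n+1.$$
By (1.1), for $t\le t'$ we have $m(t,z)=T_{t,t'}(z)\,m(t',z)$. Here $T_{t,t'}(z)$ is a composition of real Möbius automorphisms of $\mathbb C_+$ and translations by nonnegative multiples of $z$. It maps $\mathbb C_+$ into itself, and its inverse maps $\mathbb C_-$ into itself. For real $z$ it is an isometry commuting with conjugation.

Fix a constant $\ell_0\in\mathbb C_-$ and define
$$\ell(t,z)=T_{0,t}(z)^{-1}\ell_0,\qquad A(t,z)=d\big(m(t,z),\overline{\ell(t,z)}\big).$$
On the real axis $A$ does not depend on $t$. By the Schwarz–Pick lemma,
$$|A(t,z)-A(t,z')|\le2d(z,z').\tag{2.2}$$

In Sections 2–4, $E$ is a bounded measurable set with $\log w\in L^1(E)$. Since $\log^+|m_0|$ is locally integrable, $d(m_0,i)\in L^1(E)$. Therefore
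$$V(z)=\int_E\Phi(m_0(\xi),\ell_0)\,d\omega_z(\xi),\qquad \varepsilon(z)=\omega_z(\mathbb R\setminus E)$$
are nonnegative harmonic functions.

**Lemma 2.1.** *1) $\tanh\frac12A(t,z)\le2\varepsilon(z)+2\sqrt{V(z)}$.*

*2) If $A(t,\cdot)\le\lambda$ on $B(z,1)$, then $y\,|\partial_zm(t,z)|\le C\lambda\operatorname{Im}m(t,z)$.*

*Proof.* Use disc coordinates centered at $m(t,z)$. The function $u-\bar v$ is bounded and harmonic, and its modulus at $z$ is $\tanh\frac12A(t,z)$. Its Poisson representation and (2.1) give 1). Since $\partial_z(u-\bar v)=u'$, the interior gradient estimate gives 2). $\square$

The distance between two times, as seen from $z$, is
$$S(t,t';z)=\Big|\int_t^{t'}\frac{y\,d\tau}{\operatorname{Im}m(\tau,z)}\Big|.$$
For $t\le t'$, the hyperbolic derivative of $T_{t,t'}(z)$ at $m(t',z)$ has modulus $e^{-S(t,t';z)}$. Harnack's inequality gives
$$S(t,t';z')\le e^{2d(z,z')}S(t,t';z).\tag{2.3}$$

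**Lemma 2.2.** *1) If $\operatorname{Re}z_1=\operatorname{Re}z_2$, then*
$$\big|d(m(t,z_1),m(t,z_2))-d(m(t',z_1),m(t',z_2))\big|\le S(t,t';z_1)+S(t,t';z_2).$$

*2) Let $t<t'$, let $A(t,z)\le1$ and $A(t',z)\le1$, and let $S=S(t,t';z)\ge2$. Then $T_{t,t'}(z)\mathbb C_+\subset B(m(t,z),Ce^{-S})$. The complex conjugate of $T_{t,t'}(z)^{-1}\mathbb C_-$ lies in $B(\overline{\ell(t',z)},Ce^{-S})$.*

*Proof.* 1) Let $t\le t'$. For a single translation, the points $m+hz$ and $m+hx$ lie on one vertical line, and their distance is the corresponding increment of $S$. By the triangle inequality,
$$d\big(m(t,z),T_{t,t'}(x)\,m(t',z)\big)\le S(t,t';z).$$
Apply this to $z_1$ and $z_2$, and use that $T_{t,t'}(x)$ is an isometry.

2) In disc coordinates centered at $m(t',z)$ and at $m(t,z)$, the map is $u\mapsto\alpha u/(1-\beta u)$ with $|\alpha|=e^{-S}$. Its inverse acts by $v\mapsto\beta+\alpha v$. The coordinates of $\ell(t,z)$ and $\ell(t',z)$ have modulus at most $\tanh\frac12<0.47$. Hence $|\beta|<0.54$, and both assertions follow. $\square$

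## 3. Dissipative insertions

Let $M_s$, $s\ge0$, be the flow of the Riccati equation
$$\dot u=-u+\tfrac1{20}(1-u^2).$$
It consists of Möbius maps. For $s>0$ they take the closed unit disc into the open one, because the field points inward on the circle. An *insertion of strength* $s\in(0,1]$ is a map $M$ of $\mathbb C_+$ which equals $M_s$ in some disc coordinates. Its *gain* at $(m,\ell)$ is
$$g_M(m,\ell)=s-\log\frac{|Mm-\ell|^2}{|m-\ell|^2\,|M'(m)|}.$$
Every Möbius map $T$ satisfies
$$(Tm-T\ell)^2=(m-\ell)^2\,T'(m)T'(\ell).\tag{3.1}$$
Hence the gain can be computed in disc coordinates. Let $u$ move with the flow while $v$ stays fixed. Differentiation in $s$ gives
$$\dot g=2\operatorname{Re}F,\qquad-\dot\Phi=2\operatorname{Re}F+\frac{2|u|^2}{1-|u|^2},\qquad F=\frac{\frac1{20}(v-u)-uv}{1-uv}.\tag{3.2}$$

**Lemma 3.1.** *Let $m:\mathbb C_+\to\mathbb C_+$ and $\ell:\mathbb C_+\to\mathbb C_-$ be analytic, with $\int_E\Phi(m,\ell)\,d\omega_z<\infty$. If $\varepsilon(z)\le\frac12$, then for every insertion $M$ of strength $s$*
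$$g_M(m(z),\ell(z))+\int_E\Phi(Mm,\ell)\,d\omega_z\le\int_E\Phi(m,\ell)\,d\omega_z+3s\,\varepsilon(z).$$

*Proof.* Write $\varepsilon=\varepsilon(z)$. At any positive moment of the flow, $u$ and $v$ are analytic with $\sup|u|<1$ and $|v|<1$. So $F$ is bounded and analytic. Put
$$\mathcal I=\int_E\frac{|u|^2}{1-|u|^2}\,d\omega_z .$$
We claim that
$$\int_{\mathbb R\setminus E}\operatorname{Re}F\,d\omega_z\le\mathcal I+\tfrac32\varepsilon.\tag{3.3}$$

We have $\operatorname{Re}\frac{-uv}{1-uv}\le\frac12$. Further,
$$\frac{v-u}{1-uv}=(v-u)(1+uv)+R,\qquad R=\frac{(v-u)u^2v^2}{1-uv},\qquad|R|\le\frac{4|u|^2}{1-|u|^2}.$$
By subharmonicity and the Cauchy–Schwarz inequality,
$$1-|u(z)|^2\ge\int_E(1-|u|^2)\,d\omega_z\ge\frac{(1-\varepsilon)^2}{1-\varepsilon+\mathcal I}.$$
Hence $|R(z)|\le4(2\varepsilon+4\mathcal I)$. Since $R$ is bounded and analytic,
$$\Big|\int_{\mathbb R\setminus E}R\,d\omega_z\Big|=\Big|R(z)-\int_ER\,d\omega_z\Big|\le8\varepsilon+20\,\mathcal I.$$
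So the left side of (3.3) is at most $\frac12\varepsilon+\frac1{20}(12\varepsilon+20\,\mathcal I)$, which proves the claim.

Now (3.2), (3.3) and the mean value property of $F$ give
$$\dot g(z)\le-\int_E\dot\Phi\,d\omega_z+3\varepsilon.$$
Integrate from $s_0>0$ to $s$ and let $s_0\to0$. The passage to the limit is justified by dominated convergence. Indeed, by (3.2), during the flow $\Phi$ exceeds its initial value by at most $-g\le C-2\log|1-uv|$, with the initial $u$, and this function is $\omega_z$-integrable. $\square$

Now put insertions of strength $s$ into the composition $T_{0,N}(z)$ at $k$ distinct times. Keep $m(N,z)$ and $\ell_0$ as the data at the two ends. This produces modified functions $\tilde m(t,z)\in\mathbb C_+$ and $\tilde\ell(t,z)\in\mathbb C_-$. If $\tilde T$ is the modified composition, put
$$U(z)=\log\frac{|\tilde T(m(N,z))-\ell_0|^2}{|\tilde T'(m(N,z))|}.$$
This function is harmonic in $z$. By (3.1), one more insertion $M$ at a new time $t$ increases $U$ by $s-g_M(\tilde m(t,z),\tilde\ell(t,z))$. Consequently the sum $\Gamma(z)$ of the successive gains is harmonic, and it *does not depend on the order* in which the insertions are made.

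**Lemma 3.2.** *If $\varepsilon(z)\le\frac12$, then $\Gamma(z)\le V(z)+3sk\,\varepsilon(z)$.*

*Proof.* Make the insertions in order of decreasing time. To the left of those already made, $\tilde\ell=\ell$, and the boundary function $\Phi(\tilde m(t,\cdot),\ell(t,\cdot))$ does not depend on $t$. Thus the inequalities of Lemma 3.1 telescope. The first integral is $V(z)$, and the last is nonnegative. $\square$

**Lemma 3.3.** *Let $0<\lambda\le1$ and $d(m,\bar\ell)\ge\lambda/4$. There is an insertion of strength $s=\lambda/40$ with $g_M(m,\ell)\ge s\lambda/200$.*

*Proof.* Choose disc coordinates with $u=0$ and $v>0$. Then $v\ge\lambda/10=4s$. During the flow $0\le u\le s/20$, so $2F\ge2(v/20-2u)\ge v/20$. Apply (3.2). $\square$

## 4. A Bessel inequality in the presence of gaps

Put
$$D(x,y)=\int_{\mathbb R\setminus E}\frac{\min(|\xi-x|,y)}{(\xi-x)^2}\,d\xi .$$
If $x\in(a,b)$ and $\Lambda(x)<\infty$, then $D(x,y)$ decreases to $0$ as $y\to0$. Summing Poisson kernels gives
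$$\sum_{j\ge0}\varepsilon(x+i2^{-j}y)\le CD(x,y).\tag{4.1}$$

Fix an interval $I_0$ of length $y_0$ and a number $\delta>0$ below a sufficiently small absolute constant. Let
$$Y=\{x\in I_0:\ D(x,y_0)\le\delta,\ \ V(x+iy)\le\delta^2\ \text{ for }0<y\le y_0\}.$$
A half-open dyadic subinterval $I$ of $I_0$ is *good* if it meets $Y$. Let $z_I$ be the point at height $|I|$ above its center, and put
$$A(t,I)=\max_{B(z_I,3)}A(t,\cdot).$$
By (4.1), Harnack's inequality and Lemma 2.1, there is $\lambda_0=C\delta$ such that for all good $I$ and all $t$
$$A(t,\cdot)\le\lambda_0,\qquad\varepsilon\le\lambda_0\qquad\text{on }B(z_I,4).\tag{4.2}$$

For $x\in Y$ and $y'\le y\le y_0$, Lemma 2.1 now gives $\operatorname{Im}m(t,x+iy')\ge(y'/y)^{1/2}\operatorname{Im}m(t,x+iy)$. Hence $S(t,t';x+iy')\le(y'/y)^{1/2}S(t,t';x+iy)$. For good $I$ define
$$S_I(t,t')=\sup\{S(t,t';z_{I'}):I'\subset I\text{ good}\}.$$
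This is a pseudometric on $[0,\infty)$. By (2.3) it is comparable to $S(t,t';z)$ for $z\in B(z_I,4)$, and for good $I'\subset I$
$$S_{I'}\le S_I,\qquad S_{I'}\le C(|I'|/|I|)^{1/2}S_I.\tag{4.3}$$

Let $0<\lambda\le\lambda_0$. A *$\lambda$-tile* is a pair $(t,I)$ with $I$ good and
$$A(t,I)>\lambda,\qquad\varepsilon(z_I)\le c_0\lambda,\qquad c_0=e^{-4}/1200.$$
Its *window* is $W=\{t':S_I(t,t')\le L\}$, where $L=C_0\log(1/\lambda)$ and $C_0$ is a sufficiently large absolute constant.

**Lemma 4.1.** *Let $\mathcal P$ be a family of $\lambda$-tiles $P=(t_P,I_P)$ whose rectangles $W_P\times I_P$ are pairwise disjoint. Then*
$$\sum_{P\in\mathcal P}|I_P|\le\lambda^{-3}|I_0|.$$

*Proof.* We may assume that $\mathcal P$ is finite, and we take $N$ larger than all $t_P$. Choose $\zeta_P\in B(z_{I_P},3)$ with $A(t_P,\zeta_P)>\lambda$. By (2.2), $A(t_P,\cdot)>\lambda/2$ on the ball $B_P=B(\zeta_P,\lambda/4)$.

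Start a planar Brownian motion $Z$ at $z_0=z_{I_0}$. Let $\tau$ be its exit time from $O=\{z\in\mathbb C_+:\varepsilon(z)<\frac12\}$. Let $\Omega_P$ be the event that $Z$ hits $B_P$ before $\tau$ and, when continued, first meets $\mathbb R$ in $I_P$.

*Step 1.* We show that
$$\operatorname{Prob}\Omega_P\ge\frac{c\,|I_P|}{y_0\log(1/\lambda)}.\tag{4.4}$$
This is clear if $z_0\in B_P$, so suppose otherwise. Let $\mathcal G$ and $\mathcal G_O$ be the Green's functions of $\mathbb C_+$ and $O$. Take $x\in I_P\cap Y$ and put
$$f(z)=\int_{\mathbb R\setminus E}\min\big(|\xi-x|/y_0,\,1\big)\,d\omega_z(\xi).$$
Suppose $\varepsilon(z)=\frac12$. The interval $|\xi-x|\le|z-x|/5$ has $\omega_z$-measure less than $\frac14$, so $f(z)\ge c\min(|z-x|/y_0,1)$. By (4.2), $d(z,z_0)\ge1$, and therefore
$$\mathcal G(z,z_0)\le C\min(\operatorname{Im}z/y_0,1)\le Cf(z).$$
By the maximum principle, $\mathcal G_O(\cdot,z_0)\ge\mathcal G(\cdot,z_0)-Cf$ in $O$. On the other hand,
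$$\mathcal G(\zeta_P,z_0)\ge c|I_P|/y_0,\qquad f(\zeta_P)\le Cf(x+i|I_P|)\le CD(x,y_0)|I_P|/y_0.$$
Since $\delta$ is small, $\mathcal G_O(z_0,\zeta_P)\ge c|I_P|/y_0$. On $\partial B_P$ we have $\mathcal G_O(\cdot,\zeta_P)\le C\log(1/\lambda)$. This bounds from below the probability of hitting $B_P$ before $\tau$. From any point of $B_P$ the motion exits through $I_P$ with probability at least $c$, and (4.4) follows.

*Step 2.* We make insertions of strength $s=\lambda/40$ along the path. Suppose that $Z$ hits $B_P$ for the first time, before $\tau$, at a point $z$. Simultaneous hits are treated in a fixed order. If an insertion has already been made at a time in $W_P$, do nothing.

Otherwise all earlier insertions are at $S(\cdot,\cdot\,;z)$-distance at least $cL$ from $t_P$. By Lemma 2.2 and the choice of $C_0$, the values $\tilde m(t_P,z)$ and $\tilde\ell(t_P,z)$ are then within hyperbolic distance $\lambda/8$ of the unmodified ones. So Lemma 3.3 applies, and we make the insertion it provides at time $t_P$.

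After $k$ insertions consider the harmonic function
$$X_k=V+3sk\,\varepsilon-\Gamma.$$
By Lemma 3.2 it is nonnegative in $O$. Thus between insertions $X_k(Z)$ is a nonnegative local martingale, hence a supermartingale. At the point $z$ of a new insertion we have $\varepsilon(z)\le e^4c_0\lambda$, and so
$$X_{k+1}(z)\le X_k(z)+3s\varepsilon(z)-s\lambda/200\le X_k(z)-s\lambda/400.$$
Let $k_*\le\#\mathcal P$ be the total number of insertions. Optional stopping gives
$$c\lambda^2\,\mathbb E\,k_*\le X_0(z_0)=V(z_0)\le C\delta^2.$$

If $\Omega_P$ occurs, then at the end $W_P$ contains an insertion time. For a given path, all such $P$ have the exit point in $I_P$, so their windows are disjoint. Hence $\sum_P\operatorname{Prob}\Omega_P\le\mathbb E\,k_*$. Together with (4.4) this proves the lemma, $\delta$ being small. $\square$

The next lemma is a John–Nirenberg estimate in which the gaps are charged only at the scales where they occur.

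**Lemma 4.2.** *Let $I$ be an interval, $\lambda>0$ and $K\ge1$. Let $f$ be analytic and $h$ positive harmonic in $\mathbb C_+$. Call a pair $(x,y)$, with $x\in I$ and $0<y\le|I|$, regular if $|\operatorname{Im}f|\le\lambda+h$ in the triangle*
$$\{x'+iy':\ \tfrac12(y+|x'-x|)<y'<2|I|\}.$$
*There is a set $\mathcal N$ with $|\mathcal N|\le Ce^{-K}|I|$ such that for regular $(x,y)$ with $x\notin\mathcal N$, and for $y\le y_1\le y_2\le|I|$,*
$$|f(x+iy_1)-f(x+iy_2)|\le CK\lambda+C\int_{y_1}^{y_2}h(x+i\eta)\,\frac{d\eta}\eta .$$

*Proof.* Let $\Omega$ be the union of the triangles of all regular pairs. It is star-shaped with respect to the point $z^*$ at height $\frac32|I|$ above the center of $I$. In $\Omega$ we have $0\le\operatorname{Im}f+\lambda+h\le2\lambda+2h$. Map $\Omega$ onto the disc and split the Herglotz measure of the middle function accordingly. This gives $f=f_1+f_2$, analytic in $\Omega$, with
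$$|\operatorname{Im}f_1|\le\lambda,\qquad|\operatorname{Im}f_2|\le h,\qquad\operatorname{Re}f_1(z^*)=0.$$
For regular $(x,y)$, at each point $x'+iy'$ of the narrower triangle $y+|x'-x|\le y'\le\frac32|I|$ we have
$$|f_1'|\le C\lambda/y',\qquad|f_2'|\le Ch/y'.\tag{4.5}$$
The second bound accounts for the integral in the assertion. It remains to estimate the set of $x$ for which $|\operatorname{Re}f_1(x+iy)|>2K\lambda$ for some regular $(x,y)$.

Take finitely many such pairs $(x_l,y_l)$ with disjoint intervals $[x_l-y_l,x_l+y_l]$. The union of their narrower triangles is bounded below by the graph of $\varphi(x')=\min_l(y_l+|x'-x_l|)$. It is bounded above by a segment of length at most $4|I|$, on which $|f_1|\le C\lambda$.

The functions $e^{\pm f_1/2\lambda}$ have argument at most $\frac12$ in modulus, and the graph has slope $\pm1$. Since $\frac12+\frac\pi4<\frac\pi2$, Cauchy's theorem gives
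$$\int\exp\frac{|\operatorname{Re}f_1(x'+i\varphi(x'))|}{2\lambda}\,dx'\le C|I|.$$
For $|x'-x_l|\le y_l/4$ we have $\frac34y_l\le\varphi(x')\le\frac54y_l$. By (4.5) the integrand is at least $ce^K$ there. So $\sum y_l\le Ce^{-K}|I|$, and Vitali's covering lemma finishes the proof. $\square$

## 5. Measures with large polynomials

First let $[a,b]=[-2,2]$ and $x=\zeta+1/\zeta$, with $\zeta=e^{i\theta}$ on the unit circle. A *Szegő weight* is an even function $\rho(\theta)\ge0$ with $\rho$ and $\log\rho$ integrable. It corresponds to the measure with density $w=\rho/(\pi\sqrt{4-x^2})$. Integrals over the circle are taken with respect to $d\theta/2\pi$.

For $x_*\in(-2,2)$ and $0<\kappa<1$ define in the unit disc
$$F(\zeta)=F_{x_*,\kappa}(\zeta)=\exp\Big\{\frac\kappa2\int_{[-2,2]\setminus E}\frac{\operatorname{sgn}(\xi-x_*)\,d\xi}{\xi-\zeta-1/\zeta}\Big\}.$$
Then $F(0)=1$ and $|\arg F|\le\kappa\pi/2$, so $F$ is an outer function in $H^1$. Its boundary values over $E$ are positive, and we regard them as a function of $x$.

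**Lemma 5.1.** *For every Szegő weight $\rho$ there are Szegő weights $\rho_n$, equal to $\rho$ over $E$ and converging to $\rho$ weakly in $L^1$, and a real function $\phi(\theta)$, such that*
$$\rho\,P_n(x,\rho_n)^2-2F\cos^2(n\theta-\phi)\to0\quad\text{in measure over }E.$$

*Proof.* Let $\Delta,f,h\in H^2$ be outer and positive at $0$, with
$$|\Delta|^2=\rho,\qquad|f|^2=|F|^2/\operatorname{Re}F,\qquad h=F/f.$$
They have real Taylor coefficients. On the circle put
$$R=\frac{\Delta}{\bar\Delta}\cdot\frac{h-\bar f}{f},\qquad\rho_n=\rho\operatorname{Re}\frac{1+R\zeta^{2n}}{1-R\zeta^{2n}},\qquad Q_n=\sqrt2\operatorname{Re}\frac{\zeta^{-n}f}{\Delta}.$$
Then $|R|=|\operatorname{Im}F|/|F|\le\sin(\kappa\pi/2)<1$, and $R=0$ over $E$. So the $\rho_n$ are even, uniformly comparable to $\rho$, and equal to $\rho$ over $E$. They converge weakly to $\rho$ by the Riemann–Lebesgue lemma.

Expanding the Poisson kernel gives
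$$Q_n\rho_n=\sqrt2\operatorname{Re}\sum_{j\ge0}\zeta^{(2j+1)n}R^j\Delta h.$$
Let $\Pi$ be a real polynomial in $x$ of degree at most $n$, with coefficient $\beta$ at $x^n$. Then $\zeta^n\Pi\Delta\in H^2$ takes the value $\beta\Delta(0)$ at the origin. The projections of $\zeta^{2nj}R^jh$ onto the nonpositive frequencies have norms whose sum over $j\ge1$ tends to $0$. Hence, uniformly in $\Pi$,
$$\int\Pi\,Q_n\rho_n=\sqrt2\,\beta\,\Delta(0)h(0)+o(1)\|\Pi\|_{L^2(\rho)}.\tag{5.1}$$

Since $\Delta$ is outer, $f/\Delta$ is a limit in $L^2(\rho)$ of real polynomials in $\zeta$. So there are polynomials $\Pi_n$ in $x$ of degree $n$ with $\|\Pi_n-Q_n\|_{L^2(\rho)}\to0$, whose leading coefficients tend to $f(0)/(\sqrt2\Delta(0))>0$. By (5.1), the norm of $\Pi_n$ in $L^2(\rho_n)$ tends to $f(0)h(0)=1$. Also by (5.1), its projection onto the polynomials of lower degree tends to $0$. Therefore $\|P_n(\cdot,\rho_n)-Q_n\|_{L^2(\rho)}\to0$. Over $E$ we have $|f|^2=F$, and the lemma follows with $\phi=\arg(f/\Delta)$. $\square$

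**Lemma 5.2.** *There is a measure $\sigma$ on $[-2,2]$, equal to Lebesgue measure on $E$, such that $\limsup\pi\sqrt{4-x^2}\,P_n(x)^2\ge2e^{\Lambda(x)/2}$ almost everywhere on $E$.*

*Proof.* List the rational pairs $(x_*,\kappa)$ so that each occurs infinitely often. Start with Lebesgue measure on $[-2,2]$. At step $k$ apply Lemma 5.1 to the current weight, with the $k$-th pair and a large degree $n_k$, and call the resulting measure $\sigma^{(k)}$. Put
$$E_k=\{x\in E:\ \pi\sqrt{4-x^2}\,P_{n_k}(x)^2>2\kappa^2F_{x_*,\kappa}(x)\}.$$
The phases $n\theta-\phi(\theta)$ equidistribute modulo $2\pi$ on every set of positive measure. So for large $n_k$, with some $\eta(\kappa)>0$,
$$|E_k\cap I|>\eta(\kappa)|E\cap I|\tag{5.2}$$
for all dyadic intervals $I$ with $|I|\ge2^{-k}$ and $|E\cap I|>0$. Also choose a compact set $K_k\subset[-2,2]\setminus E$ with $\sigma^{(k)}([-2,2]\setminus(E\cup K_k))<2^{-k}$.

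Condition (5.2) survives a small change of finitely many moments. By the weak convergence in Lemma 5.1, we can take the later degrees so large that the following hold: $\sigma^{(k)}$ converges weakly to a measure $\sigma$; all conditions (5.2) hold for the polynomials of $\sigma$; and $\sigma^{(l)}([-2,2]\setminus(E\cup K_k))<2^{-k}$ for all $l\ge k$. The last property shows that the limit of the parts off $E$ is carried by $\bigcup K_k$. Hence $\sigma$ equals Lebesgue measure on $E$.

By (5.2) and the density theorem, almost every $x\in E$ lies in infinitely many of the sets $E_k$ belonging to a given pair. So the upper limit in question is at least $2\sup\kappa^2F_{x_*,\kappa}(x)$. Finally, with $r=|x_*-x|$, we have almost everywhere on $E$
$$\frac2\kappa\log F_{x_*,\kappa}(x)=\int_{\xi\notin E,\ |\xi-x|>r}\frac{d\xi}{|\xi-x|}\ \pm\ \mathrm{p.v.}\!\int_{\xi\notin E,\ |\xi-x|<r}\frac{d\xi}{\xi-x},$$
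both integrals being taken within $[-2,2]$. As $r\to0$, the first tends to $\Lambda(x)$ and the second to $0$. $\square$

To work inside $\mathrm{Sz}(E)$ we need a lower bound in terms of right limits. It holds for any compactly supported measure.

**Lemma 5.3.** *If $m'$ belongs to a right limit of $J$, then*
$$\limsup_{n\to\infty}\pi wP_n^2\ge|m'|^2/\operatorname{Im}m'\quad\text{almost everywhere on }\Sigma.$$

*Proof.* Let $m_{n_k}\to m'$. Write $u_n$ and $u_\infty$ for $m_n$ and $m'$ in fixed disc coordinates. Take $x_0\in\Sigma$ at which $m_0$ is approximately continuous and $m_0(x_0)\in\mathbb C_+$. Put $\ell_0=\overline{m_0(x_0)}$ and $z=x_0+iy$, and let $v_n$ be the coordinate of $\ell(n,\cdot)$.

In $L^2(\omega_z)$ the function $u_n-u_n(z)$ is orthogonal to the bounded antianalytic functions. So by (2.1),
$$\int|u_n-u_n(z)|^2d\omega_z\le\int|u_n-\bar v_n|^2d\omega_z\le4\int\Big|\frac{m_0-m_0(x_0)}{m_0-\overline{m_0(x_0)}}\Big|^2d\omega_z=:\beta(y).$$
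Here $\beta(y)\to0$ as $y\to0$. The same bound holds for $u_\infty$. Thus any weak-star limit of $|u_{n_k}-u_\infty|^2$ has Poisson integral at most $4\beta(y)$ at $z$, and so it vanishes almost everywhere on $\Sigma$. Passing to a subsequence, we have $m_{n_k}\to m'$ almost everywhere on $\Sigma$.

Let $U$ be an interval, and let $B\subset\Sigma$ be the set where $\theta_{n_k}\notin U$ for all $k\ge k_0$. Theorem A gives $\int_B\omega_{m'(x)}(U)\,dx=0$, so $|B|=0$. Hence, for almost every $x\in\Sigma$, every real number is a limit point of $\theta_{n_k}(x)$. It remains to use (1.3) and the identity $\sup_{\theta\in\mathbb R}\theta^2/|m-\theta|^2=|m|^2/(\operatorname{Im}m)^2$. $\square$

**Lemma 5.4.** *For homogeneous $E$ there is $\sigma\in\mathrm{Sz}(E)$, with at most one mass point in each gap, such that $P_n(x)$ is unbounded at almost every point of $E_\infty=\{x\in E:\Lambda(x)=\infty\}$.*

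*Proof.* We may assume $|E_\infty|>0$. Put
$$k(z)=\frac12\int_{[a,b]\setminus E}\frac{d\xi}{\xi-z},\qquad H(z)=\frac{\sqrt{(z-a)(z-b)}}{\cosh k(z)},$$
with the branch of the root that behaves like $z$ at infinity. The boundary values of $\arg H$ are $\pi/2$ on $E$, and $0$ or $\pi$ elsewhere. Hence
$$H(z)=z-q+\int\frac{d\nu(\xi)}{\xi-z}$$
with a finite positive measure $\nu$. Off $E$ the function $H$ is meromorphic and has no zeros. So it has at most one pole $x_j$ in each gap, with mass $\alpha_j=\nu(\{x_j\})$.

For a finite set $\mathcal S$ of indices let
$$\sigma_{\mathcal S}=\tfrac12\nu|_E+\sum_{j\in\mathcal S}\alpha_j\delta_{x_j},\qquad r_{\mathcal S}(z)=\int\frac{d\sigma_{\mathcal S}(\xi)}{\xi-z}.$$
The functions $M_+=z-q+r_{\mathcal S}$ and $M_-=H-M_+$ define a two-sided Jacobi matrix which is reflectionless on $E$. Its spectrum is $E$, since off $E$ the function $H$ has no zeros and $M_\pm$ have no common poles. By Theorem B, $\frac12\nu|_E=w\,dx$, the measure $\sigma_{\mathcal S}$ is in $\mathrm{Sz}(E)$, and its coefficients are almost periodic, hence recurrent.

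Let $\sigma'$ be obtained from $\sigma_{\mathcal S}$ by changing the masses $\alpha_j$ to arbitrary positive numbers. By Theorem B its Jacobi matrix has a right limit with $m'=r_{\mathcal S}/\sigma_{\mathcal S}(\mathbb R)$. Lemma 5.3 gives
$$\limsup_{n\to\infty}\ \pi w\,|P_n(\cdot,\sigma')|\ge|r_{\mathcal S}|/\sqrt{\nu(\mathbb R)}\quad\text{almost everywhere on }E.\tag{5.3}$$

Next we show that
$$\sum_j\frac{\alpha_j}{|x_j-x|}=\infty\quad\text{for almost every }x\in E_\infty.\tag{5.4}$$
The function $\tanh k$ is the Stieltjes transform of a finite positive measure $\nu'$. This measure is singular, because the boundary values are real almost everywhere. The difference
$$\tanh k-\frac i{\cosh k}=\tanh\Big(\frac k2-\frac{i\pi}4\Big)$$
is bounded in $\mathbb C_+$. Therefore, on $(a,b)$,
$$\sqrt{(\xi-a)(b-\xi)}\,d\nu'=\sum_j\alpha_j\delta_{x_j}.$$
At almost every $x\in E$ the limit $k(x)$ is finite and real. At such a point $\operatorname{Im}\tanh k(x+iy)\ge c(x)\operatorname{Im}k(x+iy)$ for small $y$, with $c(x)>0$. Integrating against $dy/y$, we see that $\Lambda(x)=\infty$ implies $\int|\xi-x|^{-1}d\nu'=\infty$. This is (5.4).

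Divide the indices into consecutive finite blocks, so that the sum (5.4) over the $i$-th block exceeds $4i$ on $E_\infty$ outside a set of measure $2^{-i}$. Renumber each block so that its points $x_j$ go from left to right, and write $r_l=r_{\{1,\dots,l\}}$. As $l$ runs through a block, $\operatorname{Re}r_l(x)$ first decreases by the part of the sum coming from $x_j<x$, and then increases by the remaining part. Hence $\limsup_l|r_l(x)|=\infty$ almost everywhere on $E_\infty$.

Now add positive masses at $x_1,x_2,\dots$ to $w\,dx$, one at a time. After the $l$-th, by (5.3), there is $N_l$ such that
$$\max_{n\le N_l}\pi w|P_n|>\frac{|r_l|}{2\sqrt{\nu(\mathbb R)}}$$
on $E$ outside a set of measure less than $2^{-l}$. Take the later masses so small that this remains true for the final measure $\sigma$. By the Borel–Cantelli lemma, $P_n(x,\sigma)$ is unbounded almost everywhere on $E_\infty$. The density of $\sigma$ is $w$. The Green's function is summable over the points $x_j$, since each of them is a mass point of the left half of the matrix belonging to $\mathcal S=\emptyset$. So $\sigma\in\mathrm{Sz}(E)$. $\square$

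## 6. Main Theorem

**Theorem.** *Let $\sigma$ be a positive measure with compact support. Let $E\subset[a,b]$ be a measurable set with $\int_E\log w\,dx>-\infty$. Then, for almost every $x\in E$ with $\Lambda(x)<\infty$,*
$$\lim_{y\to0}\ \sup_{n\ge0}\ d\big(m_n(x+iy),m_n(x)\big)=0.\tag{6.1}$$

We first prove a quantitative statement on one interval, in the notation of Section 4.

**Lemma 6.1.** *For all $x\in Y$ outside a set of measure at most $|I_0|/2$,*
$$d\big(m(t,x+iy),m(t,x+iy_0)\big)\le C\delta\log(1/\delta)\qquad(t\ge0,\ 0<y\le y_0).$$

*Proof.* Put $\lambda_k=2^{-k}\lambda_0$ and $L_k=C_0\log(1/\lambda_k)$ for $k\ge1$, and put $\lambda_\infty=0$.

*Selection of tiles.* For each $k$ go through the good intervals in order of decreasing length. At each interval add $\lambda_k$-tiles to a family $\mathcal P_k$ as long as the rectangles remain disjoint. By Lemma 4.1 each interval is used finitely often. By maximality and (4.3),
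$$\text{for every $\lambda_k$-tile $(t,I)$ there is $(t',I')\in\mathcal P_k$ with $I'\supset I$ and $S_I(t,t')\le2L_k$.}\tag{6.2}$$

For $(t',I')\in\mathcal P_k$ write $m(t',\cdot)$ and $\ell(t',\cdot)$ as $u$ and $v$ in disc coordinates centered at $m(t',z_{I'})$. By (2.1), the imaginary parts of $u+v$ and of $i(u-v)$ are bounded in modulus by $A(t',\cdot)$. Apply Lemma 4.2 to these two functions on $I'$, with
$$\lambda=2\lambda_k,\qquad h=2e^3c_0^{-1}\varepsilon,\qquad K=5\log(1/\lambda_k).$$
By Lemma 4.1, the exceptional sets of all selected tiles have total measure at most $C\sum_k\lambda_k^2|I_0|\le|I_0|/2$.

*The level function.* Fix $x\in Y$ outside these sets, and fix $t$. Let $I_j\ni x$ be the dyadic interval of length $2^{-j}y_0$. Put $z_j=x+i|I_j|$, $\varepsilon_j=\varepsilon(z_{I_j})$ and $S_j=S_{I_j}$. Let $k(j)$ be the least $k\ge1$ for which there is $(t',I')\in\mathcal P_k$ with
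$$I'\supset I_j,\qquad S_j(t,t')\le2L_k+1.$$
If there is no such $k$, put $k(j)=\infty$. By (4.3), $k(j)$ does not increase with $j$. We claim that
$$S_j(t,t')\le1,\ \ i\le j\quad\Longrightarrow\quad A(t',I_i)\le2\lambda_{k(j)}+2\varepsilon_i/c_0.\tag{6.3}$$

Suppose not. By (4.2) there is $k'\ge1$ with $\lambda_{k'}<A(t',I_i)\le2\lambda_{k'}$. Then $k'<k(j)$ and $\varepsilon_i\le c_0\lambda_{k'}$, so $(t',I_i)$ is a $\lambda_{k'}$-tile. By (6.2) there is $(t'',I'')\in\mathcal P_{k'}$ with $I''\supset I_i$ and $S_i(t',t'')\le2L_{k'}$. Then $S_j(t,t'')\le2L_{k'}+1$, contrary to the definition of $k(j)$. This proves (6.3).

Taking $t'=t$ in (6.3) and using Lemma 2.1, we get
$$d\big(m(t,z_j),m(t,z_{j+1})\big)\le C(\lambda_{k(j)}+\varepsilon_j).\tag{6.4}$$

*Estimate on a block.* Let $k(j)=k<\infty$ for $j_1\le j\le j_2$. We show that
$$d\big(m(t,z_{j_1}),m(t,z_{j_2+1})\big)\le C\lambda_k\log(1/\lambda_k)+C\sum_{j=j_1}^{j_2}\varepsilon_j.\tag{6.5}$$
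Let $(t',I')\in\mathcal P_k$ be a tile as in the definition of $k(j_1)$. By (4.3) there is an integer $r\le C\log(1/\lambda_k)$ such that $S_j(t,t')\le\lambda_k$ for $j\ge j_1+r$. The first $r$ steps and the last step are covered by (6.4). So it remains to pass from $j_3=j_1+r$ to $j_2$, in the case $j_3<j_2$.

By (6.3) with $j=j_2$, we have $A(t',I_i)\le2\lambda_k+2\varepsilon_i/c_0$ for all $i\le j_2$. The balls $B(z_{I_i},3)$ with $I_{j_2}\subset I_i\subset I'$ cover the triangle of the pair $(x,|I_{j_2}|)$. So this pair is regular for both functions attached to $(t',I')$, and Lemma 4.2 gives
$$|u(z_{j_3})-u(z_{j_2})|\le C\lambda_k\log(1/\lambda_k)+C\sum_{j=j_3}^{j_2}\varepsilon_j.$$
The same lemma, with (4.1) and (4.2), shows that $|u|\le C\delta\log(1/\delta)\le\frac12$ at both points. Hence the hyperbolic distance between $m(t',z_{j_3})$ and $m(t',z_{j_2})$ satisfies the same bound. By Lemma 2.2, replacing $t'$ by $t$ costs at most $C\lambda_k$. This proves (6.5).

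Each value of $k$ is taken on at most one block of consecutive indices. Add (6.5) over these blocks and (6.4) over the indices with $k(j)=\infty$, and use (4.1). The result is $d(m(t,x+iy_0),m(t,z_j))\le C\delta\log(1/\delta)$ for every $j$. Intermediate heights add at most $C\delta$. $\square$

*Proof of the Theorem.* Suppose that the uniform Cauchy criterion for (6.1) fails on a set of positive measure where $\Lambda<\infty$. Then there are $\eta>0$ and a set $E'\subset E\cap(a,b)$ of positive measure on which $\Lambda<\infty$ and
$$\sup_n\ \sup_{y,y'\le y_0}d\big(m_n(x+iy),m_n(x+iy')\big)>\eta\quad\text{for all }y_0>0.$$
Choose $\delta$ so small that the bound in Lemma 6.1 is less than $\eta/2$. After shrinking $E'$, we may assume that $D(x,y_0)\le\delta$ on $E'$ for all small $y_0$.

Since $d(m_0,i)\in L^1(E)$, Fatou's theorem gives a density point $x_0$ of $E'$ with
$$\int_Ed\big(m_0(\xi),m_0(x_0)\big)\,d\omega_{x_0+iy}(\xi)\to0\qquad(y\to0).$$
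Take $\ell_0=\overline{m_0(x_0)}$, and let $I_0$ be centered at $x_0$. By (2.1), $V(z_{I_0})\to0$ as $y_0\to0$. By the Hardy–Littlewood inequality, the set of $x\in I_0$ with $\sup_{y\le y_0}V(x+iy)>\delta^2$ has measure at most $C\delta^{-2}V(z_{I_0})|I_0|$. Thus $|E'\cap Y|>|I_0|/2$ for small $y_0$, which contradicts Lemma 6.1. $\square$

*Proof of Theorem 0.1.* Let $x\in E\cap(a,b)$ be a point at which $\Lambda(x)<\infty$ and (1.2), (6.1) hold. Choose $n_k$ along which $|\Psi_n(x)|$ tends to its upper limit and the shifted matrices converge to a right limit $J'$. By (6.1), $m'(x+iy)$ has a limit $m'(x)\in\mathbb C_+$, and $m_{n_k}(x)\to m'(x)$.

By Theorem A, the bounded harmonic function
$$\frac{M_+-i}{M_++i}-\overline{\Big(\frac{M_--i}{M_-+i}\Big)}$$
has zero boundary values almost everywhere on $E$. Its modulus at $x+iy$ is therefore at most $2\varepsilon(x+iy)$, which tends to $0$. Hence $-1/G'(x+iy)\to2i\operatorname{Im}M_+(x)$, and by (1.2)
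$$\limsup_{n\to\infty}|\Psi_n(x)|^2=\frac{|m'(x)|^2}{\operatorname{Im}m'(x)}=2\lim_{y\to0}|G'(x+iy)|.$$
The spectrum of $J'$ lies in $[a,b]$, so
$$G'(z)=\frac{-1}{\sqrt{(z-a)(z-b)}}\exp\Big\{\frac1\pi\int_a^b\frac{\arg G'(\xi)-\pi/2}{\xi-z}\,d\xi\Big\}.$$
The numerator in the integral vanishes almost everywhere on $E$, and elsewhere its modulus is at most $\pi/2$. This proves 1). Part 2) follows from 1) and Lemma 5.2 by an affine change of variable. $\square$

*Proof of Corollary 0.2.* Part 2) is Lemma 5.4. For 1), recall that the equilibrium measure of $E$ dominates the restriction to $E$ of that of $[a,b]$. So every measure in $\mathrm{Sz}(E)$ satisfies $\int_E\log w\,dx>-\infty$. The Main Theorem therefore applies both to $J$ and to the half-line restriction of $\tilde J$.

For fixed $z\in\mathbb C_+$, Theorem B shows that $\tilde m_n(z)$ is almost periodic, stays in a compact subset of $\mathbb C_+$, and satisfies $d(m_n(z),\tilde m_n(z))\to0$. By (6.1), all three properties pass to almost every $x\in E$ with $\Lambda(x)<\infty$. At such a point, (1.2) shows that $|\tilde\Psi_n|$ is almost periodic and that
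$$\frac{|\Psi_n|}{|\tilde\Psi_n|}\to1,\qquad\frac{\Psi_n/\tilde\Psi_n}{\Psi_{n-1}/\tilde\Psi_{n-1}}=\frac{p_nm_n}{\tilde p_n\tilde m_n}\to1.$$
This gives (0.3), with suitable values of $\gamma_n=\arg(\Psi_n/\tilde\Psi_n)$. $\square$

We finish with the Cantor sets of [11, Section 1]. At step $j$ the central fraction $\varkappa_j\in(0,1)$ is removed from each remaining interval, and $\sum\varkappa_j<\infty$. The resulting set $E$ is homogeneous.

**Corollary 6.2.** *If $\sum j\varkappa_j<\infty$, then for every $\sigma\in\mathrm{Sz}(E)$ the polynomials are bounded and satisfy (0.3) almost everywhere on $E$. If $\sum j\varkappa_j=\infty$, then for some $\sigma\in\mathrm{Sz}(E)$ they are unbounded almost everywhere on $E$.*

*Proof.* The constants in this proof depend on $E$. Step $j$ creates $2^{j-1}$ gaps of length comparable to $\varkappa_j2^{-j}$. A gap of length $l$ contributes at most $Cl\log(C/l)$ to $\int_E\Lambda\,dx$. Hence
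$$\int_E\Lambda\,dx\le C\sum_j\varkappa_j\big(j+\log(1/\varkappa_j)\big),$$
which is finite if $\sum j\varkappa_j<\infty$.

Conversely, let $x\in E$. For each $i$ consider the interval of generation $i$ that has the same parent as the one containing $x$ but is different from it. These intervals are disjoint. The $i$-th lies within $C2^{-i}$ of $x$ and contains gaps of total length at least $c2^{-i}\sum_{j>i}\varkappa_j$. So $\Lambda(x)\ge c\sum_j(j-1)\varkappa_j$. Both assertions now follow from Corollary 0.2. $\square$
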